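\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FZ}{\mathcal{FZ}^{\max}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cv}{\mathrm{CV}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dep}{depth}

\begin{document}

\title[The boundary of the free splitting complex]{The dimension of the boundary of the free splitting complex}
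\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $r\ge3$ the Gromov boundary of the free splitting complex of $F_r$ has topological dimension exactly $2r-4$. The same holds for the graph of maximally cyclic splittings, whose boundary is a space of classes of trees in the boundary of Outer space.
\end{abstract}

\maketitle

\section{Introduction}

The group $\Out(F_r)$ acts on the Outer space $\cv_r$ of Culler and Vogtmann \cite{CV}, and on several Gromov hyperbolic graphs that play the role of the curve graph. Among these are the \emph{free splitting complex} $\FS_r$ and the \emph{graph of maximally cyclic splittings} $\FZ_r$. The vertices of $\FZ_r$ are the one-edge splittings of $F_r$ over trivial or maximal cyclic subgroups, those of $\FS_r$ are the splittings over the trivial group, and adjacency means having a common refinement.

The boundaries of such graphs organize the trees in $\partial\cv_r$. For instance, Horbez \cite{Ho} identified $\partial\FZ_r$ with the space of $\mathcal Z^{\max}$-averse trees modulo compatibility. These include the limit trees of random walks, whose branching was studied by Kapovich, Maher, Pfaff and Taylor \cite{KMPT}. Much is known about individual trees of this kind, and far less about the spaces that they form. Our main theorem computes the dimension of two of these boundaries.

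\begin{theorem}\label{th:main}
Let $r\ge3$ and let $X$ be $\FS_r$ or $\FZ_r$. Then
\[
\dim\partial X=2r-4.
\]
Moreover, $\partial X$ contains a compact subset of dimension $2r-4$.
\end{theorem}

The virtual cohomological dimension of $\Out(F_r)$ is $2r-3$. So Theorem~\ref{th:main} has the form of the Bestvina--Mess formula for hyperbolic groups \cite{BM}, although the action on $X$ is far from proper.

The heart of the theorem is the lower bound. It rests on the following connectivity at infinity. Let $K$ be the spine of $\cv_r$, with its coarse projection to $X$.

\begin{theorem}\label{th:acyclic}
Let $r$ and $X$ be as above, and let $o\in X$. For every $R$ there is an $R'$ such that every reduced rational cycle in $K$ of dimension at most $2r-5$ projecting outside $B(o,R')$ bounds a chain projecting outside $B(o,R)$.
\end{theorem}

\subsection*{Connections to previous work}
Following Gabai's work on ending lamination spaces \cite{Ga}, Bestvina, Horbez and Wade \cite{BHW} bounded the dimensions of the boundaries of the intersection, free factor and cyclic splitting graphs by $2r-3$, $2r-2$ and $3r-5$. For the last two they noted the lower bound $3r/2-3$ in even rank, which comes from surfaces. They posed the problem of narrowing the gap, and left the free splitting complex open. Theorem~\ref{th:main} settles the dimension problem for $\FS_r$ and $\FZ_r$. It does not determine the dimension for the three graphs of \cite{BHW}, whose bounded sets are larger.

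Bestvina and Feighn \cite{BF00} proved that $K$ is $(2r-5)$-connected at infinity. Theorem~\ref{th:acyclic} uses their result, and in homology it replaces compact sets by preimages of balls of $X$. These preimages contain subcomplexes of the full dimension $2r-3$ that are invariant under large subgroups. In a related direction, Bestvina, Chaika and Hensel \cite{BCH} proved that the boundary of the free factor graph is path connected for $r\ge18$.

Several of our tools adapt known ideas. Section~\ref{sec:stable} uses a filtration of Harder--Narasimhan type. The tree in Section~\ref{sec:balls} is a version of Guirardel's skeleton of a transverse covering \cite{Gu}. Section~\ref{sec:upper} uses the blue--red argument of Handel and Mosher \cite{HM} and common descendants in the spirit of Hilion and Horbez \cite{HH}.

\subsection*{Outline of paper}
Section~\ref{sec:background} contains background and a coarse notion of codimension. In Section~\ref{sec:stable} we fix a simplicial $F_n$-tree $T$ and show that the free splittings with no short map to $T$ form a $(2n-5)$-acyclic complex. Section~\ref{sec:languages} introduces metrics on $F_r$ defined by languages, and Section~\ref{sec:good} shows how to use vertex groups to make a family of marked graphs large in such a metric. These are combined in Section~\ref{sec:balls} to push $(2r-4)$-dimensional families off any ball of $X$. In Section~\ref{sec:outward} we show that the pushing can be directed away from a base point, so that it can be iterated. Section~\ref{sec:upper} proves the upper bound, and Section~\ref{sec:main} constructs the compact subset of $\partial X$.

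\section{Background}\label{sec:background}

Fix $r\ge3$, put $F=F_r$ and $d=2r-3$, and drop the subscript from $\FS_r$ and $\FZ_r$. All constants may depend on $r$. Homology has rational coefficients, and chain maps preserve augmentations.

\subsection{Sphere systems and the spine}\label{ss:spheres}
Let $P=M_{n,b}$ be the connected sum of $n$ copies of $S^1\times S^2$ with $b$ open balls removed. Its boundary spheres are its \emph{legs}. The sphere complex $\cS(P)$ is contractible if $n\ge1$ \cite{Ha}. If $n=0$, its vertices are the partitions of the legs into two sets of size at least $2$. The complex $\cS_n=\cS(M_{n,0})$ is the free splitting complex of $F_n$. We identify a sphere system with its dual graph of groups, whose vertices are the complementary \emph{pieces}. Put
\[
m(P)=2n+b-2,\qquad w(P)=2n+b/2-2 .
\]
If $Q$ ranges over the pieces of a nonempty system $\tau$ in $P$, then $m(Q)\ge1$ and
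\begin{equation}\label{eq:add}
m(P)=\sum m(Q),\qquad w(P)=|\tau|+\sum w(Q).
\end{equation}

The \emph{depth} of a simplicial complex is the least $j$ with $\widetilde H_{j-1}\ne0$. It is $0$ for the empty complex and $\infty$ for an acyclic one, and it is additive under joins. We often filter an augmented chain complex, graded by number of vertices, so that the graded pieces are spanned by the simplices $\tau_0\cup\tau$ with $\tau_0$ fixed and $\tau$ in some complex $\Delta$. Such a piece has no homology below degree $|\tau_0|+\dep\Delta$.

A system \emph{fills} if its pieces are simply connected. The spine $K(P)$ has a cube $(\Gamma,\Phi)$ of dimension $|\Phi|$ for each system $\Gamma$ and each $\Phi\subset\Gamma$ such that $\Gamma\setminus\Phi$ fills. Faces arise by deleting a sphere from $\Phi$, or from both $\Phi$ and $\Gamma$. The spine is contractible \cite{CV,Ha}. Write $K_n=K(M_{n,0})$ and $K=K_r$. For $n\ge2$ the complex $K_n$ has dimension $2n-3$. By \cite{BF00}, it is $(2n-5)$-connected at infinity and $H_c^{2n-3}(K_n)\ne0$.

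Let $E_n\subset K_n\times\cS_n$ consist of the cells $(\Gamma,\Phi,\sigma)$ with $\varnothing\ne\sigma\subset\Gamma\setminus\Phi$. Its fibers over $K_n$ are simplices, and its fiber over an open simplex $\sigma$ is the product of the spines of the pieces of $\sigma$. So both projections are homology equivalences over every subcomplex. The group $\Out(F_n)$ acts properly and cocompactly on $K_n$ and $E_n$.

Fix a basis $a_1,\dots,a_r$ of $F$, with Cayley tree $\T$, and a point of $\partial F$ that lies in the boundary of no proper free factor. This point defines an end of every free splitting. The projection of that end to the axis or fixed point of $a_1$ is the \emph{canonical base vertex}. Collapse maps respect canonical base vertices.

\subsection{The two hyperbolic graphs}
Both $\FS$ and $\FZ$ are hyperbolic. Folding paths between free splittings, guided by morphisms with at least two gates at every point, project to uniform unparameterized quasigeodesics in both \cite{HM,BF14,Ma,Ho}. Hence geodesics of $\FS$ are uniform unparameterized quasigeodesics of $\FZ$. A cube $(\Gamma,\Phi)$ projects to the set of spheres of $\Gamma$, which has diameter at most $1$. We use this projection to measure distances between cells in $\FS$ and $\FZ$.

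\begin{lemma}\label{lem:fill}
Let $X$ be $\FS$ or $\FZ$. Every finite subcomplex $L\subset K$ is null-homotopic in a subcomplex whose cells are uniformly close in $X$ to geodesics joining cells of $L$.
\end{lemma}

\begin{proof}
Take a rose that is a collapse of a graph in $L$. The contraction of Outer space by folding paths (see \cite{GL07}) moves each tree to the simplex of this rose along a folding path. Send the vertex of the rose to a continuously chosen point on the axis of one petal. Then the guiding morphisms have at least two gates at every point. Now compose with the retraction to $K$.
\end{proof}

Two trees are \emph{compatible} if some tree admits alignment-preserving maps onto both. This is a closed condition \cite{GL17}. For $T\in\overline{\cv}_r$, let $\mathcal R(T)$ be the set of vertices $S$ of $\FZ$ such that some tree of $\overline{\cv}_r$ is compatible with both $T$ and $S$. The tree $T$ is \emph{$\mathcal Z^{\max}$-averse} if $\mathcal R(T)=\varnothing$. We use the following results of Horbez \cite[Sections 5 and 7]{Ho}.
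\begin{enumerate}
\item The sets $\mathcal R(T)$ have uniformly bounded diameter in $\FZ$.
\item A tree compatible with a $\mathcal Z^{\max}$-averse tree is $\mathcal Z^{\max}$-averse.
\item A tree compatible with no vertex of $\FZ$ collapses onto a mixing tree, and a mixing tree compatible with no vertex of $\FZ$ is $\mathcal Z^{\max}$-averse.
\end{enumerate}

\begin{lemma}\label{lem:acyl}
For every $k$ there is an $\ell$ such that, if $x,x'\in\FZ$ are at distance at least $\ell$, then only finitely many $g\in\Out(F)$ move both $x$ and $x'$ by at most $k$.
\end{lemma}

\begin{proof}
First let $T,T'\in\overline{\cv}_r$ be compatible, with $\mathcal R(T)\neq\varnothing$. We claim that $\mathcal R(T)$ meets $\mathcal R(T')$. If one of the trees does not have dense orbits, it collapses onto a vertex of $\FZ$, which lies in both sets. Otherwise their common refinement $T+T'$ has trivial arc stabilizers, and so lies in $\overline{\cv}_r$. By (2) and (3) it collapses onto a tree compatible with a vertex of $\FZ$, and this vertex lies in both sets. By (1), two vertices joined by a chain of $j$ successively compatible trees are therefore at distance $O(j)$.

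Suppose that distinct elements $g_i$ move $x$ and $x'$ by at most $k$. Choose $\Gamma,\Gamma'\in\cv_r$ projecting near $x,x'$, and pass to a subsequence so that $g_i\Gamma\to T$ and $g_i\Gamma'\to T'$. Taking limits of paths in $\FZ$ gives chains of length $O(k)$ from $x$ to $T$ and from $x'$ to $T'$. The rescaling factors tend to infinity. So an equivariant quasi-isometry $\widetilde\Gamma\to\widetilde\Gamma'$ induces an equivariant bi-Lipschitz homeomorphism $T\to T'$, and $T$ is compatible with $T'$. Thus $d(x,x')=O(k)$.
\end{proof}

\subsection{Codimension}
Let $Y$ be a contractible, locally finite complex with a cocompact group action, such as $K_n$ or $E_n$. A \emph{gauge} is a function $t$ from the cells of $Y$ to $\N\cup\{\infty\}$ that does not decrease on passing to faces. Thus $\{t>C\}$ is a subcomplex.

\begin{df}
A family of gauges has \emph{codimension at least $c$} if for every $C$ there is a $C'\ge C$ such that
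\[
H_i(Y,\{t>C'\})\longrightarrow H_i(Y,\{t>C\})
\]
is zero for all $i<c$ and all $t$ in the family. A \emph{$D$-pushing} of a subcomplex $L$ into a subcomplex $L'$ is a chain map $C_*(L)\to C_*(L')$ that sends each cell to a chain within distance $D$ of it in $Y$.
\end{df}

By cocompactness, a $D$-pushing is homotopic to the inclusion by a chain homotopy of displacement bounded in terms of $D$. Call a family \emph{Lipschitz} if $t(e')\le\kappa\, t(e)$ for adjacent cells, with $\kappa$ uniform. Such a family has codimension at least $c$ if, for every $C$, the $(c-1)$-skeleton can be pushed into $\{t>C\}$ with $D$ independent of $t$. The next lemma is a converse. We will also use its special case $s\equiv\infty$.

\begin{lemma}\label{lem:push}
Consider an invariant family of pairs $(s,t)$ of gauges. Call $t$ a \emph{limit} if it is the pointwise limit of $t_k$ for pairs $(s_k,t_k)$ with $s_k(e)\to\infty$ for some cell $e$. Suppose that the limits have codimension at least $c$. Then for every $C$ there are $L,D$ such that, for every pair $(s,t)$, the $(c-1)$-skeleton of $\{s>L\}$ has a $D$-pushing into $\{t>C\}$.
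\end{lemma}

\begin{proof}
We treat the $j$-skeleton by induction on $j<c$. Given $C$, take $C'$ from the definition, and take pushings $\rho$ of the $(j-1)$-skeleta into $\{t>C'\}$. If the claim fails, there are pairs $(s_k,t_k)$ and $j$-cells $e_k$ with $s_k(e_k)\to\infty$ such that $\rho_k(\partial e_k)$ has no filling in $\{t_k>C\}$ within distance $k$ of $e_k$. After translating and passing to a subsequence, $e_k=e$ and $t_k\to t$. For large $k$ the cycles $\rho_k(\partial e)$ lie in a fixed finite subcomplex of $\{t>C'\}$. So they all bound in a fixed finite subcomplex of $\{t>C\}$. That subcomplex lies in $\{t_k>C\}$ for large $k$, a contradiction.
\end{proof}

\section{Stable sphere systems and splittings of large volume}\label{sec:stable}

The main result of this section is Theorem~\ref{th:volume}. We begin with its local version.

\subsection{Stability}
Let $P=M_{n,b}$ with $b\ge1$ and $m(P)\ge1$, and let $V=\pi_1P$. A system $\tau$ in $P$, possibly empty, has a dual $V$-tree, and the lifted legs are attached to its vertices. We consider two kinds of data. In each, $x$ denotes an equivariant map from the vertices of this tree to a space $Z$, and sums run over $V$-orbits.

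A \emph{star datum} is a $V$-set of \emph{gates} with an equivariant assignment of a gate to each lifted leg. Here $Z$ is a union of rays with a common origin, one for each gate. For a leg $\lambda$, put $\beta_\lambda(z)=-|z|$ on the ray of its gate and $\beta_\lambda(z)=|z|$ elsewhere. Writing $x_\lambda$ for the position of the vertex carrying $\lambda$, set
\[
h_\tau(x)=\sum_{\text{edges }uv}d(x_u,x_v)+\sum_\lambda\beta_\lambda(x_\lambda).
\]

A \emph{line datum} gives $p$ legs the sign $\epsilon_\lambda=1$ and the other $q$ legs the sign $-1$, in such a way that the \emph{slope} $\mu=(p-q)/m(P)$ satisfies $|\mu|<1$. This is equivalent to $n+\min(p,q)\ge2$. Here $Z=\R$ with the trivial action, and
\[
h_\tau(x)=\sum_{\text{edges }uv}|x_u-x_v|-\sum_\lambda\epsilon_\lambda x_\lambda+\mu\sum_v m(v)\,x_v .
\]

In both cases $h_\tau$ is convex. Call $\tau$ \emph{stable} if $h_\tau\ge0$. We require the empty system to be stable, which is automatic for a line datum. The stable systems form a subcomplex $\Lambda(P)\subset\cS(P)$.

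The \emph{color} of a lifted leg is its gate or its sign. A sphere is \emph{monochrome} if it cuts off a simply connected submanifold in a lift of which all legs of $P$ have one color. Moving the corresponding vertex toward that color shows that a monochrome sphere is unstable. So $\Lambda(P)$ lies in the full subcomplex $\cA(P)$ spanned by the other spheres.

\begin{lemma}\label{lem:ambient}
If $n\ge1$, then $\cA(P)$ is acyclic. If $n=0$ and no color occurs on more than $b-2$ legs, then $\dep\cA(P)\ge b-3$. In particular $\dep\cS(M_{0,b})\ge b-3$.
\end{lemma}

\begin{proof}
Let $n\ge1$. We show by induction on $m(P)$ that every full subcomplex containing all nonseparating spheres is acyclic. Filter $\cS(P)$ by the set $\tau_0$ of omitted spheres in a simplex. If $\tau_0\neq\varnothing$, the graded piece is a join over the pieces of $\tau_0$. One of these has positive rank, and its factor is acyclic by induction. So the subcomplex has the homology of $\cS(P)$.

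Let $n=0$ and induct on $b$, the case $b=3$ being trivial. Fix legs $x,y$ of different colors. A system partitions the other legs into sets $A_1,\dots,A_k$: the maximal sets that one of its spheres cuts off from both $x$ and $y$, and singletons. Filter by this partition. Each $A_i$ with $|A_i|\ge2$ contributes one sphere, together with the complex $\cA$ for $A_i$ and one more leg of a new color. By induction these contribute at least $\sum(|A_i|-1)=b-2-k$ to the degree.

The remaining spheres separate $x$ from $y$. They form the order complex of the poset
\[
\{J\subset\{1,\dots,k\}: J\not\subset I_x,\ J^c\not\subset I_y\},
\]
where $I_x$ and $I_y$ index the singletons having the color of $x$ and of $y$. The sets $I_x,I_y$ are disjoint and proper. If both are empty, we have a $(k-2)$-sphere, of depth $k-1$. Otherwise the maps $J\mapsto J\setminus I_x$ and then $J\mapsto J\cup I_y$ deform the poset to one with a least or a greatest element. So there is no homology below degree $b-3$.
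\end{proof}

\begin{proposition}\label{prop:stable}
We have $\dep\Lambda(P)\ge w(P)+1$ for a line datum, and $\dep\Lambda(P)\ge w(P)$ for a star datum.
\end{proposition}

\begin{proof}
These bounds hold for $\cA(P)$ by Lemma~\ref{lem:ambient}. Indeed, when $n=0$, a line datum has $p,q\ge2$, and a star datum has no color on more than half of the legs.

For $\tau\in\cA(P)$ consider
\[
H_\tau(x)=h_\tau(x)+\tfrac12\sum_v m(v)|x_v|^2 .
\]
This function is strictly convex and has a unique minimizer $x$. The minimum is $0$ if $\tau$ is stable and negative otherwise. It takes only finitely many values, because once a ray is chosen for each vertex, $H_\tau$ is one of finitely many functions of the numbers $|x_v|$. By \eqref{eq:add}, the function for a face of $\tau$ is a restriction of $H_\tau$. So the minimum defines a finite filtration of $\cA(P)$ by subcomplexes, starting with $\Lambda(P)$.

Let $\tau$ be unstable, and let $\tau_0\subset\tau$ consist of the edges not collapsed by $x$. By uniqueness, a face of $\tau$ has the same minimum exactly when it contains $\tau_0$. The first variation of $H_\tau$ at $x$ is a sum of independent terms, one for each piece $Q$ of $\tau_0$. If $x_Q$ is the origin of a star, the term is that of a star datum on $Q$. Otherwise it has the form given by a line datum, with slope $\mu_Q=|x_Q|$ in the star case and $\mu_Q=\mu+x_Q$ in the line case. Stationarity gives $\mu_Q=(p_Q-q_Q)/m(Q)$.

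We check that $|\mu_Q|<1$. Take $Q$ with $|\mu_Q|$ maximal, say $\mu_Q>0$. Then all edges of $\tau_0$ at $Q$ have negative sign. If $\mu_Q\ge1$, then $n_Q+q_Q\le1$. So either $Q$ is cut off by a monochrome sphere or $\tau_0$ is empty. The first case is excluded since $\tau\in\cA(P)$, and the second since the empty system is stable.

The graded piece of $\tau_0$ is therefore given by the join of the complexes $\Lambda(Q)$. This join lies in $\cA(P)$, because a monochrome sphere disjoint from $\tau_0$ is monochrome in its piece.

Now induct on $m(P)$, treating line data first. For a line datum, $\tau_0$ has at least two pieces, all with line data. By \eqref{eq:add}, the quotient $\cA(P)/\Lambda(P)$ has no homology below degree $w(P)+2$. For a star datum, at least one piece has a line datum and any piece with a star datum has smaller $m$. So the quotient has no homology below degree $w(P)+1$. The long exact sequence gives both bounds.
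\end{proof}

\subsection{Volume in a simplicial tree}
Let $n\ge2$. A simplicial $F_n$-tree $T$ is \emph{admissible} if it has no inversions and no global fixed point, and its segments of length $3$ have trivial stabilizers. In such a tree, the set of points moved at most $C$ by each of two noncommuting elements has diameter bounded in terms of $C$. Otherwise both elements would shift a long segment along itself, and their commutator would fix a long segment.

For $\sigma\in\cS_n$, consider equivariant maps $f$ from the vertices of its dual tree to $T$. Let $\vol_T(\sigma)$ be the infimum of $\sum d(f(u),f(v))$, summed over orbits of edges $uv$. It is infinite exactly when some vertex group of $\sigma$ is not elliptic in $T$. It does not decrease on passing to faces.

\begin{theorem}\label{th:volume}
If $T$ is admissible, then $H_i(\cS_n,\{\vol_T>C\})=0$ for all $C$ and all $i<2n-3$.
\end{theorem}

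\begin{proof}
The maps $f$ form a product of subtrees of $T$, on which the total length is convex. Subdivide this product into cells as follows. Record the open cell of $T$ containing each $f(v)$, and record the order of $f(u)$ and $f(v)$, including equality, whenever $uv$ is an edge with both images in one open edge of $T$. The total length is affine on cells and integral at their vertices. So finite volumes are attained and are integers, and the minimizers form a contractible subcomplex $\mathrm{Min}(\sigma)$.

This subcomplex is finite. It is bounded by admissibility, so it suffices to check local finiteness. Move from a minimizer $f$ into an adjacent cell of minimizers. Consider a maximal subtree on which $f$ is constant and whose vertices all move in the same direction. Some edge leaving this subtree is mapped by $f$ into that direction, or else moving the subtree back would reduce the length. The stabilizers of its vertices fix the direction. So the direction is determined by an embedded path in the quotient graph and a half-edge at its end, which leaves finitely many choices.

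It suffices to show that the subquotient complex spanned by the $\sigma$ of volume exactly $C$ has no homology in degrees $|\sigma|<2n-2$. Replace it by the quasi-isomorphic double complex $\bigoplus_\sigma C^*(\mathrm{Min}(\sigma))$, where face maps act by restriction and $q$-cochains have degree $|\sigma|-q$. Filter by $q$.

A cell of $\mathrm{Min}(\sigma)$, with interior point $f$, comes from a unique cell of $\mathrm{Min}(\sigma_0)$, where $\sigma_0$ is the nonempty set of edges not collapsed by $f$. Its dimension $q$ is the number of pieces of $\sigma_0$ mapped into open edges of $T$. The first variation of length at $f$ defines a line datum of slope $0$ on each of these $q$ pieces, and a star datum on each other piece. By convexity, $f$ is a minimizer for $\sigma\supset\sigma_0$ exactly when $\sigma$ is stable in every piece. So the graded piece is given by the join of the complexes $\Lambda(Q)$. By Proposition~\ref{prop:stable} and \eqref{eq:add}, it has no homology below degree
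\[
|\sigma_0|+\Big(\sum w(Q)+q\Big)-q=2n-2. \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:volume}
For every $C$ there is a $D$ such that, for every admissible $T$, the $(2n-4)$-skeleton of $E_n$ has a $D$-pushing into the subcomplex of cells $(\Gamma,\Phi,\sigma)$ with $\vol_T(\sigma)>C$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:volume} and Lemma~\ref{lem:push}, it suffices to see that a pointwise limit of gauges $\vol_{T_k}$ is either identically infinite or of the same form. If it is finite somewhere, the generators move base points $x_k\in T_k$ a bounded amount. The based ultralimit $T$ is admissible. Maps of bounded total length stay at bounded distance from $x_k$, by admissibility. So the limit is $\vol_T$.
\end{proof}

\section{Languages and overlaps}\label{sec:languages}

A \emph{language} $\cL$ is a set of reduced words in the basis of $F$ that contains the letters and is closed under subwords and inverses. For vertices $x,y\in\T$, let $\nu_\cL(x,y)$ be the least number of words of $\cL$ whose concatenation labels $[x,y]$. This is an $F$-invariant metric, and it does not increase on passing to subsegments.

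Let $\alpha\colon F_n\to F$ be an embedding onto a free factor. The \emph{$\cL$-size} of a marked graph $\Gamma$ is the minimum of $\sum\nu_\cL(f(u),f(v))$ over $\alpha$-equivariant maps $f$ from the vertices of $\widetilde\Gamma$ to those of $\T$, summed over the edges of $\Gamma$. Giving $(\Gamma,\Phi)$ and $(\Gamma,\Phi,\sigma)$ the size of $\Gamma$ defines gauges on $K_n$ and $E_n$. They form a Lipschitz family by the triangle inequality.

For a nontrivial finitely generated $H\le F$, let $\T_H$ be its minimal subtree. Call $H$ \emph{$(\cL,k)$-short} if its core graph $\T_H/H$ can be subdivided into at most $k$ arcs with labels in $\cL$. We will often use the following observation. If $H$ has rank at most $r$ and is generated by elements that move $x$ a bounded $\nu_\cL$-distance, then $H$ is short and $x$ is $\nu_\cL$-close to $\T_H$, with controlled constants. Indeed, the loops of these generators cover the core graph.

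A subgroup is \emph{root-closed} if it contains $g$ whenever it contains a nontrivial power of $g$. In its core graph, a closed path labeled $u^j$ closes after reading $u$.

\begin{lemma}\label{lem:overlap}
Let $A,B$ be core graphs of root-closed subgroups, each subdivided into at most $k$ arcs. The label of any embedded path $\gamma$ in their fiber product is a concatenation of boundedly many subwords of labels of these arcs. The bound depends only on $k$.
\end{lemma}

\begin{proof}
We use the critical factorization theorem \cite[Chapter 8]{Lo}. It says that a word of length at least $2$ and least period $p$ has a \emph{critical cut}: for no $0<j<p$ do the $j$ letters before the cut agree with the $j$ letters after it wherever both are defined.

Induct on the number of arcs of $A$ and $B$ that are completely crossed by the projections of $\gamma$. If there are none, two subwords suffice. Otherwise let $e$ be a longest such arc, say in $A$, with label $u$, length $\ell$ and least period $p$. Remove the two end segments of $\gamma$ that project to partial arcs of $B$. It suffices to bound the number of remaining crossings of $e$ in a given direction, since the induction hypothesis applies between crossings.

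These crossings give paths in $B$ labeled $u$, which are pairwise distinct at each position and use only arcs of length at most $\ell$. The case $\ell=1$ is clear. The critical cuts of these paths are at least $p$ apart along each oriented arc of $B$. So there are at most $2k(\ell/p+1)$ crossings, and we may assume $\ell\ge3p$.

Extend $u$ to a bi-infinite word $u^*$ of period $p$. Each of our paths extends to a unique maximal path reading a subword of $u^*$. Consider the cuts of $u$ that are congruent to the critical cut modulo $p$ and at least $p$ from both ends. Distinct images of these cuts on an oriented arc are again at least $p$ apart. So boundedly many of them lie within $2p$ of an endpoint of an arc. Each of our paths meets an endpoint, so it passes through one of these images. Hence only boundedly many maximal paths occur in $B$.

In $A$ there is one maximal path, the one through $e$. It is finite and crosses $e$ once in the given direction. Otherwise it would close up, and so would close after $p<\ell$ steps.

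From each crossing, follow $\gamma$ for as long as it reads $u^*$. Different crossings lead to different stopping points, by the last paragraph. Consider a stopping point other than the end of $\gamma$. Each of its two coordinates is either a branch point or the terminal point of the relevant maximal path. There are boundedly many such pairs.
\end{proof}

The tree $\T_H\cap\T_{H'}$ is the universal cover of a component of the fiber product, whose core is the core graph of $H\cap H'$. The fiber product has boundedly many branch points. So we obtain:

\begin{corollary}\label{cor:overlap}
For every $k$ there is a $k'$ with the following property. Let $H,H'$ be root-closed and $(\cL,k)$-short.
\begin{enumerate}
\item If $H\cap H'=1$, the set of points within $\nu_\cL$-distance $k$ of both $\T_H$ and $\T_{H'}$ has $\nu_\cL$-diameter at most $k'$.
\item Otherwise $H\cap H'$ is $(\cL,k')$-short, and $\T_H\cap\T_{H'}$ lies within $\nu_\cL$-distance $k'$ of $\T_{H\cap H'}$.
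\end{enumerate}
In particular, the points moved at most $k$ by each of two elements of a basis form a set of bounded $\nu_\cL$-diameter.
\end{corollary}

\section{Splittings with good vertex groups}\label{sec:good}

Fix a nonprincipal ultrafilter and a language $\cL$. Let $\T^*$ be the ultrapower of $\T$, with the limit metric $\nu=\nu_\cL$, which takes values in $\N\cup\{\infty\}$. A sequence $\alpha=(\alpha_k)$ of embeddings of $F_n$ onto free factors of $F$ gives an action of $F_n$ on $\T^*$. Let $t_\alpha$ be the ultralimit of the $\cL$-sizes.

\begin{df}
Let $D\colon\N\to\N$. The sequence $\alpha$ is \emph{$D$-flexible} if no orbit in $\T^*$ has finite diameter and if, when $n\ge2$, the $(2n-4)$-skeleton of $K_n$ has a $D(C)$-pushing into $\{t_\alpha>C\}$ for every $C$.
\end{df}

Let $P=M_{n,b}$ with $n,b\ge1$, and equivariantly assign a \emph{target} $z_\lambda\in\T^*$ to each lifted leg $\lambda$. Define a gauge $t_{\alpha,z}$ on $K(P)$ in the same way as $t_\alpha$, but add to the sum the distance from $z_\lambda$ to the image of the vertex carrying $\lambda$, for each leg.

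\begin{lemma}\label{lem:legs}
For fixed $D$, the gauges $t_{\alpha,z}$ with $\alpha$ a $D$-flexible sequence have codimension at least $m(P)-1=2n+b-3$.
\end{lemma}

\begin{proof}
Let $V=F_n$. The mapping class group $G$ of $P$, relative to the boundary and modulo sphere twists, acts properly and cocompactly on $K(P)$. For $n\ge2$ it is an extension $1\to V^b\to G\to\Out(V)\to1$, and for $n=1$ it contains $V^{b-1}$ with finite index \cite{CHKV}. It acts on the data $(\alpha,z)$, taken up to conjugation by $V$, and $V^b$ acts by translating the targets.

Choose a free $G$-set $\Omega$ mapping equivariantly onto the set of data, so that each datum is hit by infinitely many orbits. Fix a cell $e_0$, and let $\mathcal M$ be the $G$-module of functions $\Omega\to\Q$ on whose support $t_\omega(e_0)$ is bounded. Then
\[
H^i(G;\mathcal M)=\varinjlim_C\ \prod_{\omega\in\Omega/G}H^i(K(P),\{t_\omega>C\}).
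\]
So the lemma is equivalent to the vanishing of $H^i(G;\mathcal M)$ for $i<2n+b-3$. There is an analogous formula for $V^b$, using a product of Cayley trees.

Let $n\ge2$. On a $V^b$-orbit where the gauge is somewhere at most $C$, some point $x$ is moved a bounded amount by a fixed basis of $V$. By Corollary~\ref{cor:overlap} this point is coarsely unique. So, up to a uniform change of $C$, the sublevel sets on the orbit are the products
\[
\prod_\lambda\{u\in V:\nu(x,uz_\lambda)\le C\}.
\]
Each factor has nonempty complement, so the corresponding relative homology of the Cayley tree is concentrated in degree $1$. Thus $H^q(V^b;\mathcal M)=0$ for $q<b$. For $n=1$, take $x$ to be the first target. The same argument then applies to $V^{b-1}$ and finishes the proof.

For $n\ge2$ it remains, by the Hochschild--Serre spectral sequence, to show that $H^p(\Out(V);\mathcal M')=0$ for $p<2n-3$, where $\mathcal M'=H^q(V^b;\mathcal M)$. The ring of functions on $\Omega/V^b$ acts on $\mathcal M'$. Given an equivariant cocycle $\varphi$ on $K_n$ with values in $\mathcal M'$, there is a $C$ such that each $\varphi(e)$ is annihilated by the functions supported where $t_\alpha(e)>C$. For each point of $\Omega/V^b$, equivariantly choose a $D(C)$-pushing into $\{t_\alpha>C\}$ and a bounded homotopy from it to the inclusion. Their matrix coefficients are functions on $\Omega/V^b$, with finitely many nonzero ones for each cell. So they act on cochains with values in $\mathcal M'$. The pushing annihilates $\varphi$, and the homotopy exhibits $\varphi$ as a coboundary.
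\end{proof}

\begin{proposition}\label{prop:good}
For every $D$ and $C$ there is a $C'$ with the following property. Let $\alpha$ be a sequence of embeddings of $F_n$. Suppose that certain proper free factors of $F_n$ are called \emph{good}, that goodness passes to conjugates and to larger proper factors, and that $\alpha$ is $D$-flexible on each good factor. Let $E^{\rm good}\subset E_n$ consist of the cells whose $\sigma$ has a good vertex group. Then
\[
H_i(E^{\rm good},\{t_\alpha>C'\})\longrightarrow H_i(E^{\rm good},\{t_\alpha>C\})
\]
is zero for $i<2n-3$. Moreover, the bounding chain can be taken within a distance in $\cS_n$ of the given cycle that depends only on $n$.
\end{proposition}

\begin{proof}
\emph{A filtration.} Over each cell, put the simplex spanned by the good pieces of $\sigma$. This gives a quasi-isomorphic chain complex with generators $(\Gamma,\Phi,\sigma,A)$ of degree $|\Phi|+(|\sigma|-1)+(|A|-1)$, where $A$ is a nonempty set of good pieces, called \emph{marked}. Let $\sigma_0\subset\sigma$ consist of the spheres adjacent to marked pieces. Filter lexicographically by $|A|$, by $-\sum_{P\in A}m(P)$, and by $|\sigma_0|$. This filtration has bounded length, and its graded differential preserves $(\sigma_0,A)$. So it suffices to prove the assertion uniformly for each graded piece. The last claim will follow, since all generators of a graded piece contain $\sigma_0$.

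Fix $(\sigma_0,A)$. For fixed $(\Gamma,\Phi)$, the set $\sigma\setminus\sigma_0$ is an arbitrary set of spheres of $\Gamma\setminus\Phi$ inside the unmarked pieces of $\sigma_0$. These generators form an acyclic complex unless there are no such spheres. So we may assume that each unmarked piece $W$ is simply connected, and replace the graded piece by
\begin{equation}\label{eq:tensor}
\bigotimes_{P\in A}C_*(K(P))\otimes\bigotimes_W\widetilde C_{*-1}(\cS(W)),
\end{equation}
shifted up by $|\sigma_0|+|A|-2$ and taken modulo the generators of size greater than $C$.

\emph{Separating the pieces.} We may assume that some $\Gamma_0\supset\sigma_0$ has size at most $C$, realized by a map $f_0$. For a lifted leg $\lambda$ of a marked piece, let $z_\lambda$ be the $f_0$-image of the vertex carrying $\lambda$. Let $V$ be the stabilizer of this lifted piece. Across $\lambda$ there is another lifted marked piece, either directly or through one simply connected piece. Let $V'$ be its stabilizer, so that $V\cap V'=1$.

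If $\Gamma\supset\sigma_0$ has a map $f$ of bounded size, then $f$ sends the vertex carrying $\lambda$ close to the minimal subtrees of both $V$ and $V'$, and both groups are short. By Corollary~\ref{cor:overlap}, this image is close to $z_\lambda$. So a bound on $t_\alpha(\Gamma)$ gives a bound on the gauge $t_{\alpha,z}$ of each marked piece. Conversely, bounds on these gauges give a bound on $t_\alpha(\Gamma)$: map all vertices in $W$ to the $f_0$-image of one vertex of $\Gamma_0$ in $W$.

Up to a uniform change of thresholds, we may therefore take \eqref{eq:tensor} modulo the subcomplexes $\{t_{\alpha,z}>C\}$ of the individual factors $K(P)$. By Lemmas~\ref{lem:legs} and \ref{lem:ambient} and the K\"unneth formula, the required maps vanish below degree
\[
|\sigma_0|+|A|-2+\sum_Q(m(Q)-1)=(2n-3)+(\beta+|A|-2).
\]
Here $Q$ ranges over all pieces of $\sigma_0$, and $\beta$ is the first Betti number of its dual graph. If $\beta=0$, this graph has two leaves. They are not simply connected, so both are marked. In all cases $\beta+|A|\ge2$.
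\end{proof}

Let $\cL_0$ be the smallest language, so that $\nu_{\cL_0}$ is the word metric. For this language each size function is proper, and up to translation only finitely many of them take a value at most $C$. So \cite{BF00} and Lemma~\ref{lem:push} show that all constant sequences are $D$-flexible for one function $D$. This has the following consequence.

\begin{proposition}\label{prop:finite}
There is a $c_0$ with the following property. For every finite subcomplex $L\subset K$ of dimension at most $d-1$ and every finite set $\mathcal B$ of cells of $K$, there is a chain map $C_*(L)\to C_*(K)$ that avoids $\mathcal B$ and moves cells at most $c_0$ in $\FS$.
\end{proposition}

\begin{proof}
Call a chain map \emph{controlled} if its displacement in $\FS$ is bounded in terms of $r$. Let $\cS^\infty\subset\cS_r$ consist of the systems that do not fill. We first find a controlled chain map from $L$ to $\cS^\infty$.

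Let $Y=\cS(M_{r,1})$. Capping the leg gives a map $Y\to\cS_r$, and canonical base vertices give a section. So there is a controlled chain map from $L$ to $Y$. Let $Y'\subset Y$ consist of the systems whose base vertex has nontrivial group or is a cut point of the quotient graph. Filter $Y/Y'$ by the base piece. Its complement is a single piece $W$, and the graded piece is given by $\cS(W)$. This is acyclic unless $W=M_{0,r+1}$, in which case there is no homology below degree $(r+1)+(r-2)$. Hence $H_i(Y,Y')=0$ for $i<2r-2$.

The image of $Y'$ lies in the subcomplex $\cS'\subset\cS_r$ of systems that do not fill or whose graph has a cut point. The quotient $\cS'/\cS^\infty$ is acyclic (compare \cite{Br}). To see this, filter it by the set of nonseparating spheres, whose dual graph has a cut vertex. The graded piece is given by the complex of separating spheres that can be added. This is a cone, whose apex splits one component off the cut vertex.

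Both filtrations have bounded length, and in each graded piece all simplices share a sphere. So relative cycles in these degrees have fillings at bounded distance. By induction on skeleta we may deform our map, with control, into $Y'$ and then into $\cS^\infty$.

Now use $\cL_0$ and the constant sequence $\alpha=\mathrm{id}$, and call every nontrivial proper free factor good. Our map lifts by acyclic carriers to a controlled map $\lambda$ into $E^{\rm good}$. Take $C_0\gg C_1\gg\dots\gg C_{d-1}$, with $C_{d-1}$ at least the size of each cell of $\mathcal B$. For an $i$-cell $e$, Proposition~\ref{prop:good} inductively gives controlled chains $h(e)$ and $\psi(e)$ with
\[
\lambda(e)-h(\partial e)=\partial h(e)+\psi(e),
\]
where $\psi(e)$ lies in $\{t_\alpha>C_i\}$. The projection of $\psi$ to $K$ is the required map.
\end{proof}

\section{Pushing off balls}\label{sec:balls}

\begin{df}
Let $\cH$ be a conjugation-invariant family of nontrivial, proper, finitely generated, root-closed subgroups of $F$. Suppose that the intersections $\T_H\cap\T_{H'}$, for distinct $H,H'\in\cH$, have uniformly bounded $\nu_\cL$-diameter. The language $\cL'$ obtained by adding to $\cL$ the labels of all segments of the trees $\T_H$ is a \emph{transverse extension} of $\cL$.
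\end{df}

\begin{proposition}\label{prop:transverse}
Let $\cL'$ be a transverse extension of $\cL$, and let $2\le n\le r$. Consider the embeddings of $F_n$ onto free factors of $F$ contained in no member of $\cH$, with their $\cL$-sizes $s$ and their $\cL'$-sizes $t$. For every $C$ there are $L,D$ such that, for each of these embeddings, the $(2n-4)$-skeleton of $\{s>L\}\subset K_n$ has a $D$-pushing into $\{t>C\}$.
\end{proposition}

\begin{proof}
We show by induction on $n$ that the limits, in the sense of Lemma~\ref{lem:push}, have codimension at least $2n-3$. That lemma then gives the proposition. The set of limits is closed, so it also gives uniform pushings for the limits themselves.

Let $\alpha=(\alpha_k)$ be a sequence of these embeddings whose $\cL$-sizes tend to infinity. Write $\nu,\nu'$ for the limit metrics of $\cL,\cL'$ on $\T^*$, and let $t$ be the limit of the $\cL'$-sizes. We may assume that $t$ is finite. So some $x\in\T^*$ is moved a finite $\nu'$-distance by every element of $F_n$.

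\emph{An admissible tree.} A \emph{galaxy} is a class of points of $\T^*$ at finite $\nu$-distance from one another. A \emph{sheet} is an ultraproduct of trees $\T_{H_k}$ with $H_k\in\cH$. Two distinct sheets meet in a set of finite $\nu$-diameter. Join each sheet by an edge to each galaxy that it meets.

The resulting graph is a forest. Otherwise a segment of infinite $\nu$-length in one sheet would be covered by finitely many segments lying in galaxies or in other sheets, and each of these meets it in finite $\nu$-length. Let $T$ be the component containing the galaxy of $x$. Points at $\nu'$-distance $j$ lie in galaxies at distance at most $2j$, so $T$ is $F_n$-invariant.

The group $F_n$ fixes no galaxy, since the $\cL$-sizes diverge, and it fixes no sheet, since the stabilizer of $\T_H$ is $H$. Suppose that $g\ne1$ fixes two sheets. Its axis lies in both, hence in a single galaxy. Every galaxy fixed by $g$ meets the axis, so $g$ fixes only one galaxy. Thus $T$ is admissible.

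By Corollary~\ref{cor:overlap}, every map of finite $\cL'$-size has its image at finite $\nu'$-distance from $x$. Hence $\vol_T(\Gamma)\le2t(\Gamma)$. Suppose that $\sigma\subset\Gamma$ has all its vertex groups elliptic in $T$. Moving each piece to the nearest fixed point of its group gives
\begin{equation}\label{eq:compare}
\vol_T(\sigma)\le\kappa\, t(\Gamma),
\end{equation}
with $\kappa$ depending only on $n$.

\emph{Good factors.} Call a proper free factor $V<F_n$ good if it contains an element $g$ that is hyperbolic in $T$. The axis of $g$ in $\T^*$ meets $[x,gx]$, so it meets a galaxy of $T$. If $g$ moved some point a finite $\nu$-distance, it would fix this galaxy. If $g$ preserved a sheet, that sheet would contain the axis and be a vertex of $T$. If $g$ had an orbit of finite $\nu'$-diameter, so would the points of its axis. All three possibilities contradict hyperbolicity. So the induction hypothesis applies to $V$ when it has rank at least $2$, and $\alpha$ is $D$-flexible for $\cL'$ on every good factor, with $D$ independent of $\alpha$.

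\emph{Conclusion.} Given $C$, let $C_1$ be the constant from Proposition~\ref{prop:good}. By Corollary~\ref{cor:volume} and \eqref{eq:compare}, there is a uniformly bounded pushing $\rho$ of the $(2n-4)$-skeleton of $E_n$ into $E^{\rm good}\cup\{t>C_1\}$. Let $C'\gg C_1$, and let $z$ be a chain of dimension at most $2n-4$ with boundary in $\{t>C'\}$. Since sizes are Lipschitz, $z$ is homologous to $\rho(z)$ modulo $\{t>C_1\}$. The latter class comes from $(E^{\rm good},\{t>C_1\})$, so it vanishes modulo $\{t>C\}$. All constants are independent of $\alpha$.
\end{proof}

Call a language \emph{thin} if, for every $C$, the $(d-1)$-skeleton of $K$ has a bounded pushing into the subcomplex of size greater than $C$, where $\alpha=\mathrm{id}$. We saw that $\cL_0$ is thin. Composing two pushings, Proposition~\ref{prop:transverse} shows that a transverse extension of a thin language is thin.

Call a subgroup $H\le F$ \emph{closed} if every $g\notin H$ has an infinite orbit under the automorphisms of $F$ that fix $H$ pointwise. Closed subgroups are root-closed, and intersections of closed subgroups are closed.

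Every vertex group $H$ of a splitting in $\FZ$ is closed. For a free splitting, conjugate a complementary factor by powers of an element of $H$. For a cyclic splitting, the $j$th power of the Dehn twist fixing $H$ sends $g$ to $w_1^j\cdots w_l^jg$. Here the $w_i$ generate the stabilizers of the edges from the vertex of $H$ to its $g$-translate. These stabilizers are distinct, because maximal cyclic subgroups are self-normalizing. So the lengths of these elements tend to infinity.

\begin{lemma}\label{lem:extend}
For every thin language $\cL$ and every $k$, some thin language contains $\cL$ and the labels of all segments of $\T_H$, for all proper closed $(\cL,k)$-short subgroups $H$.
\end{lemma}

\begin{proof}
Represent $F$ faithfully by generic matrices in $\mathrm{SL}_2$. Let $\operatorname{ht}(H)\le3r$ be the transcendence degree of the field generated by the entries of the matrices of $H$. The group $\Aut(F)$ acts on the field of all entries, and an element algebraic over a fixed subfield has a finite orbit. So $\operatorname{ht}(H)<\operatorname{ht}(H')$ whenever $H$ is closed and $H\subsetneq H'$.

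Put $k_{3r}=k$, and let $k_{j-1}\ge k_j$ be the constant that Corollary~\ref{cor:overlap} gives for $k_j$. Let $\cH_j$ consist of the proper closed $(\cL,k_j)$-short subgroups of height $j$. Add their labels to $\cL$ for $j=1,\dots,3r$ in turn. Two distinct members of $\cH_j$ intersect trivially or in a member of an earlier family. By Corollary~\ref{cor:overlap}, each step is a transverse extension.
\end{proof}

From now on, let $o$ be the free splitting dual to the petal $a_1$ of the standard rose.

\begin{theorem}\label{th:balls}
For every $R$, the $(d-1)$-skeleton of $K$ has a bounded pushing into the subcomplex of cells at distance greater than $R$ from $o$ in $\FZ$.
\end{theorem}

\begin{proof}
Call a splitting \emph{$(\cL,k)$-bounded} if one can equivariantly assign to its vertices nonempty sets $B_v\subset\T$ so that $B_u\cup B_v$ has $\nu_\cL$-diameter at most $k$ for adjacent $u,v$. This property passes to refinements.

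Suppose that $S\in\FZ$ is $(\cL,k)$-bounded with $\cL$ thin. Let $S'$ be adjacent to $S$, with two-edge common refinement $\widehat S$. A vertex group $H$ of $S'$ is closed and has rank at most $r$. It acts on a subtree of $\widehat S$ with at most one orbit of edges, so it is generated by elements moving a vertex of that subtree by at most $2$. Hence $H$ is short, and the sets $B_v$ of that subtree are close to $\T_H$, with constants depending only on $k$. Assign the union of these sets to the vertex of $H$. By Lemma~\ref{lem:extend}, $S'$ is $(\cL',k')$-bounded for a thin language $\cL'$ and a constant $k'$ that depend only on $\cL$ and $k$.

The splitting $o$ is bounded for a thin language by Lemma~\ref{lem:extend}. By induction on $R$, all splittings in $B(o,R)$ are $(\cL,k)$-bounded for one thin $\cL$ and one $k$. A marked graph containing such a splitting has $\cL$-size at most $3rk$. The theorem now follows from thinness.
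\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:acyclic}]
Changing the base point only changes the constants. Fill the cycle in the contractible complex $K$, and apply the pushing of Theorem~\ref{th:balls} to the filling. The result lies outside $B(o,R)$ in $\FZ$, hence also in $\FS$. The bounded homotopy between the cycle and its image lies outside $B(o,R)$ if $R'$ is large.
\end{proof}

\section{Pushing outward}\label{sec:outward}

The pushing in Theorem~\ref{th:balls} may move cells much farther than $R$, and possibly toward $o$. We correct this with Proposition~\ref{prop:finite}. Write $|e|$ for the distance in $\FZ$ from $o$ to a cell $e$.

\begin{proposition}\label{prop:outward}
There is a $c_1$ such that every finite subcomplex $L\subset K$ of dimension at most $d-1$ admits a chain map $\psi\colon C_*(L)\to C_*(K)$ with the following property. Every cell $e''$ occurring in $\psi(e)$ is within $c_1$ of $e$ in $\FS$ and satisfies $|e''|\ge|e|+1$.
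\end{proposition}

\begin{proof}
Let $k$ be large compared with $c_0$ and the hyperbolicity constant of $\FZ$. Let $\ell$ be given by Lemma~\ref{lem:acyl} for $2k$, and put $R=2\ell+c_0+10$.

There is an $\Out(F)$-equivariant chain map $\rho$ on the $(d-1)$-skeleton of $K$ that moves every cell more than $R$ in $\FZ$. To construct it, choose $R_0\gg\dots\gg R_{d-1}=R$. For each orbit representative $e$ of dimension $i$, use Theorem~\ref{th:acyclic} to fill $\rho(\partial e)$ at distance greater than $R_i$ from $e$, and average over the finite stabilizer of $e$. By cocompactness, $\rho$ has bounded displacement in $K$.

Fix a cell $e$ of $L$. Call a cell $e'$ within $c_0$ of $e$ \emph{bad} if some $e''$ occurring in $\rho(e')$ has Gromov product $(o\cdot e'')_{e'}>\ell$ in $\FZ$. There are finitely many bad cells. Indeed, the pairs $(e',e'')$ fall into finitely many orbits. For each orbit, choose a representative, a geodesic between its two cells, and the points $x,x'$ at distances $0$ and $\ell$ along this geodesic. If the $g$-translate of the representative is bad, then $gx$ is within $k$ of $e$, and $gx'$ is within $k$ of a fixed point of a geodesic from $e$ to $o$. By Lemma~\ref{lem:acyl} there are finitely many such $g$.

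By Proposition~\ref{prop:finite}, there is a chain map $\psi_0$ on $L$, of displacement at most $c_0$, that avoids the bad cells of all $e\in L$. Put $\psi=\rho\psi_0$. If $e'$ occurs in $\psi_0(e)$ and $e''$ occurs in $\rho(e')$, then $(o\cdot e'')_{e'}\le\ell$. Our choice of $R$ gives $|e''|\ge|e|+1$.
\end{proof}

\section{The upper bound}\label{sec:upper}

Let $X$ be $\FS$ or $\FZ$. We first show that $\partial X$ is finite-dimensional, using a canonical fold sequence.

\subsection{Descendants}
Let $S$ be a free splitting tree, possibly subdivided, with a base vertex $p$. Subdivide or collapse the edges of $\T$ to get a tree $S_0$ with a simplicial map $S_0\to S$ that sends each Cayley edge $[g,ga_i]$ onto $[gp,ga_ip]$.

Two edges of $S_0$ with the same image span a segment of $\T$. Call the $F$-orbit of this segment the \emph{type} of the pair. Enumerate all types once and for all, by nondecreasing length. Equivariantly identify the pairs in order of type and, within a type, in order of distance.

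If a pair is not yet identified when its turn comes, then no edge between its members has the same image, since that would give two pairs of shorter type. So the edges between them cancel in nested pairs, which have already been identified, and the step is a Stallings fold. The pairs of one type that need such a fold are nested. We obtain a fold sequence $S_0\to S_1\to\dots\to S$.

The order of the folds depends only on types and nesting. It follows that \emph{the sequence of a pointed collapse of $S_i$ is the corresponding collapse of $S_0\to\dots\to S_i$}, up to repetitions. A \emph{descendant} of $S$ is a pointed one-edge collapse of some $S_i$, up to isomorphism. Descendants of descendants are descendants, and each $S_i$ gives at most $3r$ descendants.

Give each simplex of $\FS$ its canonical base vertex. Then $S_0\to S$ has at least two gates at every point. So the sequence is a uniform unparameterized quasigeodesic starting near $o$, and descendants of $S$ lie near a geodesic $[o,S]$.

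\begin{lemma}\label{lem:desc}
For every $j$ there is a $c$ with the following property. If $j$ free splittings have pairwise Gromov products at $o$ in $X$ at least $R+c$, where $R\ge0$, then they have a common descendant at distance at least $R$ from $o$ in $X$.
\end{lemma}

\begin{proof}
We first work in $\FS$. We claim that two descendants $u,u'$ of one splitting, at distance at least $R+c_2$ from $o$, have a common descendant at distance at least $R$, for a uniform $c_2$.

Replacing the later one by a descendant, we may assume that both come from one $S_i$. Collapse all other edges, and color the preimages of $u$ blue and those of $u'$ red. If a blue and a red edge of $S_l$ meet at a vertex of valence two outside the orbit of the base vertex, then they define the same descendant. Suppose that this does not happen in $S_l$. We bound $d(S_l,S_i)$, which proves the claim.

The blue subgraph of groups in $S_l$ has at most $3r$ components. Its Euler characteristic is therefore at most $3r$. This number never increases, stays at least $1-r$, and drops whenever a fold joins two blue components of the tree. So there are boundedly many such folds. On an interval without them, perform all the blue identifications first. This does not change the splitting obtained by collapsing the blue edges, and the remaining identifications do not change the one obtained by collapsing the red edges. So the ends of the interval are at distance at most $4$, and the claim follows.

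Two adjacent vertices of $\FS$ are descendants of the edge joining them. By induction, the vertices of a path of length at most $2^l$ have a common descendant, with a loss of at most $c_2(l+1)$ in distance from $o$. Cut a geodesic $[s,s']$ into blocks of lengths $1,2,4,\dots$ on either side of its point nearest to $o$. The $l$th block is at distance at least $(s\cdot s')_o+2^l-O(1)$ from $o$. Merge the common descendants of the blocks from the outside inward. The $l$th block loses $O(l)$ in total. So $s$ and $s'$ have a common descendant at distance at least $(s\cdot s')_o-O(1)$. At most $j$ further merges prove the lemma for $\FS$.

For $\FZ$, take the pair $s,s'$ with the least Gromov product in $\FS$. Up to bounded error, the common descendant lies on $[o,s]$ beyond a center of the triangle $o,s,s'$. Geodesics of $\FS$ are unparameterized quasigeodesics of $\FZ$, so the same is true there.
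\end{proof}

\subsection{Covers of the boundary}

\begin{proposition}\label{prop:upper}
We have $\dim\partial X\le d-1$.
\end{proposition}

\begin{proof}
Fix $R$, and call a descendant \emph{deep} if it is at distance at least $R$ from $o$ in $X$. For a deep $u$, let $\theta(u)$ be the set of deep descendants given by the first term of its sequence that gives any. For a vertex $s$ of $\FS$, let $\Theta(s)$ be the union of the sets $\theta(u)$ over its descendants $u$ at distance at least $R+1$.

Then $|\Theta(s)|\le9r^2$. Indeed, let $S_J$ be the first term in the sequence of $s$ all of whose edges are deep. Each such $u$ comes from a term $S_i$ with $i\ge J$. So $\theta(u)$ is contained in the union of the sets $\theta(v)$, over the descendants $v$ given by $S_J$.

By Lemma~\ref{lem:desc}, there is a $c$ such that for each $\xi\in\partial X$, any $9r^2+1$ of the sets $\Theta(s)$ with $(s\cdot\xi)_o\ge R+c$ have a common element. In view of their sizes, they all have a common element.

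For a pointed splitting $v$, let $U_v$ be the set of $\xi$ such that $v\in\Theta(s)$ for all $s$ in some neighborhood of $\xi$. The sets $U_v$ form an open cover of $\partial X$ of multiplicity at most $9r^2$. In a visual metric with parameter $\epsilon$, its mesh is at most a constant times $e^{-\epsilon R}$, and its Lebesgue number is at least a constant times $e^{-\epsilon R}$. Letting $R$ vary, we get a refining sequence of covers with bounded multiplicity and mesh tending to $0$. Hence $\partial X$ is finite-dimensional, by Vop\v enka's theorem \cite[Section 4.2]{En}.

By Morita's theorem \cite{Mo}, $\dim(\partial X\times[0,1])=\dim\partial X+1$. So it remains to show that this product has dimension at most $d$. Given an open cover, choose a $1$-Lipschitz function $\eta\colon\partial X\to(0,1]$ such that the ball of radius $\eta(\xi)$ about any $(\xi,a)$ lies in a member of the cover. For a large $\lambda$, let $p(\xi,a)$ be the point at distance $\lambda(1+a)/\eta(\xi)$ from $o$ on a uniform quasigeodesic ray to $\xi$.

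Every point has a neighborhood whose $p$-image has uniformly bounded diameter. Choose a locally finite cover by such sets with finite-dimensional nerve. Using Lemma~\ref{lem:fill} on the skeleta of the nerve, we get a continuous map $\partial X\times[0,1]\to K$ whose distance from $p$ in $X$ is bounded independently of $\lambda$. Pull back the open stars of a triangulation of $K$. This gives a cover of multiplicity at most $d+1$.

Suppose that $(\xi,a)$ and $(\xi',a')$ lie in one member. The distance from $\xi$ to $\xi'$ is $O(e^{-\epsilon\lambda/\eta(\xi)})$, which is less than $\eta(\xi)^2/\lambda$ for large $\lambda$. So $\lambda/\eta(\xi)$ and $\lambda/\eta(\xi')$ differ by at most $2$, and therefore $|a-a'|=O(\eta(\xi)/\lambda)$. For large $\lambda$, our cover refines the given one.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{th:main}]
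By Proposition~\ref{prop:upper}, it suffices to find a compact set $\Sigma\subset\partial X$ with $\dim\Sigma\ge d-1$.

Since $H^d_c(K)\ne0$, there is a locally finite $d$-cycle with nonzero coefficient on some cube $e_0$. Truncate it far from $e_0$, and apply the bounded pushing of Theorem~\ref{th:balls} to the boundary of the truncation. Adding the homotopy, we get a finite $d$-chain $z_0$ with nonzero coefficient on $e_0$. Its boundary $y_0$ is as far from $o$ in $\FZ$ as we wish.

Apply Proposition~\ref{prop:outward} repeatedly to get cycles $y_1,y_2,\dots$. By Lemma~\ref{lem:fill}, $y_{k+1}-y_k$ bounds a chain at uniformly bounded distance from $y_k$ in $\FS$. If $y_0$ is far enough from $o$, these chains miss $e_0$. So $y_k=\partial z_k$, where $z_k$ has nonzero coefficient on $e_0$. Since $K$ is contractible of dimension $d$, the chain $z_k$ is the only filling of $y_k$.

For each cell of $y_{k+1}$, choose a parent in $y_k$ from which it arises. This defines a locally finite forest with finitely many roots. Along a branch, the steps are bounded in $\FS$ and the distance from $o$ in $\FZ$ grows by at least $1$ at each step. So branches are uniform quasigeodesics in both graphs. The endpoints of the infinite branches form a compact set $\Sigma\subset\partial X$. Every neighborhood of $\Sigma$ in $X\cup\partial X$ contains $y_k$ for large $k$.

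Suppose that $\dim\Sigma\le d-2$, and let $R$ be large. Cover $\Sigma$ by finitely many open subsets of $X\cup\partial X$, with multiplicity at most $d-1$, such that Gromov products within each set exceed $R$. Let $\mathcal N$ be the nerve, which has dimension at most $d-2$. Triangulate the support of $y_k$. For large $k$, the star of each vertex lies in one of our sets. This defines a simplicial map from the support to $\mathcal N$.

Send each vertex of $\mathcal N$ to a vertex of $K$ in the corresponding set. By Lemma~\ref{lem:fill} and hyperbolicity, this extends to a chain map from $\mathcal N$ to $K$. For the same reason, the composite is chain homotopic to the inclusion of the support of $y_k$, through chains at distance at least $R-O(1)$ from $o$. The composite annihilates $y_k$, which has dimension $d-1$. So $y_k$ has a filling that misses $e_0$, a contradiction. Hence $\dim\Sigma\ge d-1=2r-4$.
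\end{proof}

\begin{corollary}
For $r\ge3$, the graphs $\FS_r$ and $\FZ_r$ have asymptotic dimension at least $2r-3$, and the quasi-isometry type of either graph determines $r$.
\end{corollary}

\begin{proof}
A geodesic hyperbolic space whose boundary contains a compact set of dimension $k$ has asymptotic dimension at least $k+1$; see \cite{BL} and \cite[Section 7]{JL}. The homeomorphism type of the boundary is a quasi-isometry invariant.
\end{proof}

\end{document}
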